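\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[On Abhyankar's arithmetical conjecture]
{On Abhyankar's arithmetical conjecture for the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abhyankar conjectured that the Galois groups of \'etale covers of the
affine line over a finite field of characteristic $p$ are exactly the
cyclic-by-quasi-$p$ groups. For each finite group, we prove this over all
but finitely many finite fields. We also extend Raynaud's theorem to all
large fields and realize a class of groups over the complement of a formal
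normal crossing divisor.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The Galois groups of \'etale covers of the affine line over an
algebraically closed field of characteristic $p>0$ were determined by
Raynaud \cite{Ra}, as conjectured by Abhyankar \cite{Ab1}. We study the
same question over fields that are not algebraically closed. We first fix
the terminology. All rings below are $\F_p$-algebras.

Let $G$ be a finite group and $U$ a connected scheme. A $G$-torsor $T$ over
$U$ corresponds to a conjugacy class of continuous homomorphisms
$\pi_1(U)\to G$. The image $\Gamma$ is the {\it monodromy group} of $T$,
and $T$ has $[G:\Gamma]$ connected components. The set of finite quotients
of $\pi_1(U)$ is denoted by $\pi_A(U)$. If $U$ is a geometrically connected
variety over a field $K$, the monodromy group of $T_{\overline K}$ is the
{\it geometric monodromy group} of $T$. We say that a pair $(G,Q)$
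{\it occurs over} $U$ if some connected $G$-torsor over $U$ has geometric
monodromy group $Q$. In that case $Q$ is normal in $G$, and $G/Q$ is a
quotient of the absolute Galois group $\Gal_K$.

Let $p(G)$ be the subgroup generated by the Sylow $p$-subgroups of $G$. The
group $G$ is {\it quasi-$p$} if $G=p(G)$. Raynaud's theorem says that, for
$k$ algebraically closed, $\pi_A(\A^1_k)$ consists exactly of the
quasi-$p$ groups. Harbater \cite{Ha2} extended it to all affine curves
over $k$. Pop \cite{Po1} and Harbater \cite{Ha3} solved embedding problems
with quasi-$p$ kernel for such curves.

If $q$ is a power of $p$ and $G\in\pi_A(\A^1_{\F_q})$, then $G/p(G)$ is
cyclic. Abhyankar's {\it affine arithmetical conjecture} is the converse;
see \cite[\S16]{Ab2}, \cite[\S5]{HOPS} and \cite[Conjecture 1.2]{EP}.
The following is known.
\begin{itemize}
\item[($i$)] Explicit equations of Abhyankar and his collaborators give
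many cases for classical groups in characteristic $p$, for symmetric and
alternating groups, and for some Mathieu groups (see \cite{Ab2}, \cite{EP}).
\item[($ii$)] The conjecture holds for $A_n$ and $S_n$, $n\geq p>2$, and
all $q$, by work of Bary-Soroker, Entin and Fehm \cite{BEF} and of Entin
and Pirani \cite{EP}.
\item[($iii$)] For a quasi-$p$ group, Raynaud's cover descends to some
field $\F_{p^m}$. This gives the conjecture when $q$ is a power of $p^m$,
with no control of $m$.
\item[($iv$)] If the branch locus is unrestricted, each finite group is a
regular Galois group over $\F_q(x)$ for all large $q$ (\cite{FV}, \cite{Po2}).
\end{itemize}
Related arithmetic patching results are due to Harbater and Stevenson
\cite{HS1} and to Guralnick and Stevenson \cite{GS}.

Our first result treats every finite group, with no divisibility condition
on the degree of $\F_q$ over $\F_p$.

\begin{thm}\label{finite}
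For every finite group $G$ there is a number $q_0(G)$ such that, for all
primes $p$ and all powers $q\geq q_0(G)$ of $p$,
$$G\in\pi_A(\A^1_{\F_q})\quad\Longleftrightarrow\quad
G/p(G)\ \text{is cyclic}.$$
More precisely, for these $q$ a pair $(G,Q)$ occurs over $\A^1_{\F_q}$ if
and only if $Q$ is a normal quasi-$p$ subgroup of $G$ and $G/Q$ is cyclic.
\end{thm}

The proof gives no explicit value of $q_0(G)$. It does not settle the
conjecture for the finitely many remaining fields, and in particular it
does not settle it for $\F_p$.

A field $K$ is {\it large} if every smooth $K$-curve with a rational point
has infinitely many. Equivalently, every finitely generated $K$-subalgebra
of $K((t))$ has a $K$-homomorphism to $K$ \cite[Proposition 1.1]{Po2}.
Examples are the fields that are henselian for a nontrivial valuation and
the pseudo algebraically closed (PAC) fields. The latter include all
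infinite algebraic extensions of $\F_p$.

Call a $p$-subgroup $P$ of a quasi-$p$ group $Q$ {\it admissible} if some
connected $Q$-torsor over $\A^1_{\overline\F_p}$ has an inertia group over
$\infty$ contained in $P$. {\it Every Sylow $p$-subgroup is admissible.}
Indeed, pull back Raynaud's cover by $y\mapsto y^m$, where $m$ is the
prime-to-$p$ part of the ramification index at $\infty$. The cover stays
connected because $Q$ has no nontrivial quotient of order prime to $p$,
and its inertia groups become $p$-groups by Abhyankar's lemma.
Abhyankar's inertia conjecture \cite[\S4]{HOPS} predicts that $P$ is
admissible whenever its conjugates generate $Q$. We do not use that
conjecture.

\begin{thm}\label{large}
Let $U$ be a smooth geometrically connected affine curve over a large field
$K$ of characteristic $p$. Let $Q$ be a normal quasi-$p$ subgroup of a
finite group $G$, and let $\psi:\pi_1(U)\to G$ be a continuous homomorphism
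whose image normalizes an admissible subgroup of $Q$. Then there is a
continuous homomorphism $\varphi:\pi_1(U)\to G$ such that
$$\varphi\equiv\psi \bmod Q\qquad\text{and}\qquad
\varphi(\pi_1(U_{\overline K}))\supset Q.$$
In particular, every quasi-$p$ group is the Galois group of a geometrically
connected \'etale cover of $U$ defined over $K$.
\end{thm}

For the affine line the normalizer condition is also necessary.

\begin{thm}\label{line}
Let $K$ be a large field of characteristic $p$ and $Q$ a normal subgroup of
a finite group $G$. The pair $(G,Q)$ occurs over $\A^1_K$ if and only if
$Q$ is quasi-$p$ and $G=QH$ for a subgroup $H$ such that
\begin{itemize}
\item[($i$)] $H$ is a Galois group over $K$;
\item[($ii$)] $H$ normalizes an admissible subgroup of $Q$.
\end{itemize}
If moreover $\Gal_K$ is projective, for instance if $K$ is PAC, then
$G\in\pi_A(\A^1_K)$ if and only if $G/p(G)$ is a Galois group over $K$.
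\end{thm}

The same construction works in higher dimension. For $k$ algebraically
closed, $n\geq2$ and $1\leq r\leq n$, put
$$U_{n,r}=\Spec k[[x_1,\dots,x_n]][(x_1\cdots x_r)^{-1}].$$
Abhyankar's {\it local conjecture} \cite{Ab2} states that
$G\in\pi_A(U_{n,r})$ if and only if $G/p(G)$ is abelian and generated by
$r$ elements. Harbater and Stevenson \cite{HS2} proved it for $r=1$. For
$r\geq2$, Harbater and van der Put \cite{HP} disproved it by finding further
necessary conditions, with examples due to Guralnick. We obtain a
sufficient condition for every $r$.

\begin{thm}\label{local}
Suppose that $G=p(G)H$, where $H$ is an abelian subgroup that is generated
by $r$ elements and normalizes a Sylow $p$-subgroup of $G$. Then
$G\in\pi_A(U_{n,r})$. If $p^2$ does not divide $|G|$, this condition is also
necessary.
\end{thm}

By the Frattini argument, the case $r=1$ is the theorem of \cite{HS2}.
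Combined with the Schur--Zassenhaus theorem, the same argument shows that
the local conjecture holds in its original form, for all $n$ and $r$,
whenever the order of $p(G)$ is prime to its index.

All four theorems rest on Proposition \ref{glue}, proved in section 1. It
combines two known techniques. The first is Raynaud's gluing of covers of
the line to a cover with $p$-group \cite{Ra}; see also \cite{Po1},
\cite{HS1}, \cite{Ha3}. The second is patching along a Galois orbit of
discs, as in \cite{Po2} and \cite{HJ}. We put Raynaud's cover on a disc
around a closed point whose residue field contains its field of definition.
On the boundary of the disc the cover is induced from a $p$-group, and this
lets us continue it over the ground field without new branch points.

Theorems \ref{large} and \ref{line} are deduced in section 2, Theorem
\ref{finite} in section 3, and Theorem \ref{local} in section 4. Section 5
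contains two examples. The first shows that the normalizer condition cannot
be omitted even for split extensions.

\section{Gluing a cover of the line into a small disc}

Fix a finite group $G$, a normal quasi-$p$ subgroup $Q$ and an admissible
subgroup $P\subset Q$. Let $N$ be the normalizer of $P$ in $G$.

Let $R$ be a Noetherian ring that is $t$-adically complete for a
non-zero-divisor $t$, and put $F=R[1/t]$. Let $R_1$, $R_2$, $R_0$ be the
$t$-adic completions of $R[u]$, $R[u^{-1}]$, $R[u,u^{-1}]$, and put
$$F_1=R_1[1/t],\qquad F_2=R_2[u,1/t],\qquad F_0=R_0[1/t].$$
These are the rings of a disc, of its exterior, and of the circle between
them. For a finite $F[u]$-algebra $A$ write $A_i=A\otimes_{F[u]}F_i$. For a
finite $F$-algebra $E$ write $E\langle u\rangle=E\otimes_FF_1$.

The first lemma is a standard form of formal patching.

\begin{lem}\label{patch}
Let $A$ be a finite $F[u]$-algebra and $\mathcal Q$ a finite \'etale group
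scheme over $A$. Let $T_1$, $T_2$ be $\mathcal Q$-torsors over $A_1$, $A_2$
that become isomorphic over $A_0$. Then some $\mathcal Q$-torsor over $A$
induces both $T_1$ and $T_2$.
\end{lem}

\begin{proof}
Consider the base change functor from finite $F[u]$-modules to pairs of
finite $F_i$-modules $W_i$, $i=1,2$, with an identification
$W_1\otimes F_0=W_2\otimes F_0=:W_0$. We claim that it is an equivalence.
The sequence
$$0\to F[u]\to F_1\oplus F_2\to F_0\to0$$
is exact and consists of flat $F[u]$-modules. It therefore stays exact after
tensoring with any module, and the functor is fully faithful.

Given a pair $(W_1,W_2)$, choose finite $R_i$-submodules $L_i\subset W_i$
that generate $W_i$ over $F_i$. By flatness, $L_i\otimes_{R_i}R_0$ is a
submodule $L_iR_0$ of $W_0$. After multiplying $L_2$ by a power of $t$, we
have
$$t^aL_1R_0\subset L_2R_0\subset L_1R_0$$
for some $a$. Since $L_1R_0/t^aL_1R_0=(L_1/t^aL_1)[1/u]$, the preimage $L_1'$
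of $L_2R_0$ in $L_1$ satisfies $L_1'R_0=L_2R_0$. Thus $L_1'$ and $L_2$ define a
coherent sheaf on the $t$-adic completion of $\PP^1_R$. By Grothendieck's
existence theorem \cite[III, 5.1.4]{EGA} it comes from a coherent sheaf on
$\PP^1_R$. The restriction of that sheaf to $\Spec F[u]$ induces
$(W_1,W_2)$, which proves the claim.

The equivalence respects tensor products. So the coordinate rings of $T_1$
and $T_2$ glue to a finite $A$-algebra with a coaction of $\mathcal Q$.
The morphism $\Spec R_1\sqcup\Spec R_2\to\PP^1_R$ is flat, and its image
contains all closed points because these lie over $t=0$. Hence it is
surjective, and $F[u]\to F_1\times F_2$ is faithfully flat. The property of
being a torsor therefore descends to $A$.
\end{proof}

Case ($ii$) of the next lemma goes back to Harbater \cite{Ha1} and Katz
\cite{Ka}. Case ($i$) is a twisted form of the approximation used in
\cite{Ra}.

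\begin{lem}\label{runge}
Let $B^\circ$ be a Noetherian ring that is $s$-adically complete for a
non-zero-divisor $s$, and put $B=B^\circ[1/s]$. Let $\iota:A\to B$ be a
homomorphism and $\mathcal P$ a finite \'etale group scheme of $p$-power
order over $A$. Assume that either
\begin{itemize}
\item[($i$)] $B=\iota(A)+s^aB^\circ$ for all $a\geq1$, or
\item[($ii$)] $\mathcal P$ is constant and $B=\iota(A)+sB^\circ$.
\end{itemize}
Then every $\mathcal P$-torsor over $B$ comes from a $\mathcal P$-torsor
over $A$.
\end{lem}

\begin{proof}
Suppose first that $\mathcal P=V$ is commutative and killed by $p$. On the
\'etale site there is the Artin--Schreier sequence
$$0\to V\to V\otimes_{\F_p}\mathcal O
\xrightarrow{\,1-\Phi\,}V\otimes_{\F_p}\mathcal O\to0,
\qquad \Phi(v\otimes f)=v\otimes f^p.$$
The sheaf $V\otimes\mathcal O$ is given by a finite projective $A$-module
$W$. Writing $W_B=W\otimes_AB$, we get $H^2(A,V)=0$ and
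$$H^1(A,V)=W/(1-\Phi)W,\qquad H^1(B,V)=W_B/(1-\Phi)W_B.$$

Let $L\subset W_B$ be the $B^\circ$-span of a finite set of generators of
$W$. Choose $c\geq0$ with $\Phi(L)\subset s^{-c}L$. For $a>c$ we have
$\Phi(s^aL)\subset s^{a+1}L$. Since $L$ is complete, the series
$\sum_{i\geq0}\Phi^i$ converges on $s^{c+1}L$, so
$s^{c+1}L\subset(1-\Phi)W_B$. In case ($ii$) we take a basis of $V$ as the
generators, and then $c=0$. In both cases $W_B$ is the sum of $s^{c+1}L$ and
the image of $W$. Hence $H^1(A,V)\to H^1(B,V)$ is surjective.

In general we use induction on the order of $\mathcal P$. Let $V$ be the
$p$-torsion subgroup of its center, and let $T$ be a $\mathcal P$-torsor
over $B$. By induction, $T/V$ comes from a $\mathcal P/V$-torsor over $A$.
This lifts to a $\mathcal P$-torsor $T'$ over $A$, because $H^2(A,V)=0$.
Since $V$ is central, $T$ is the twist of $T'_B$ by a class in $H^1(B,V)$.
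Lift that class to $H^1(A,V)$ and twist $T'$ by it.
\end{proof}

We now choose the cover to be glued. Since $P$ is admissible, there are a
finite field $\kappa$ and a geometrically connected $Q$-torsor $Y$ over
$\kappa[y]$ such that the smooth completion of $Y/P$ has a $\kappa$-point
over $\infty$ at which it is \'etale over $\PP^1$. Then $Y$ is induced from a
$P$-torsor over $\kappa((y^{-1}))$. By Lemma \ref{runge}($ii$), there is a
$P$-torsor $Z$ over $\kappa[y]$ with
\begin{equation}\label{infty}
Y\simeq Z\times^PQ\qquad\text{over }\kappa((y^{-1})).
\end{equation}

\begin{prop}\label{glue}
Let $A$ be a finite algebra over a polynomial ring $F[w]$, and let $X$ be an
$N$-torsor over $A$. Suppose that $A/wA=E\times E'$, where
\begin{itemize}
\item[($i$)] $\Spec A\to\Spec F[w]$ is \'etale at all points of $\Spec E$;
\item[($ii$)] $E$ contains $\kappa$, and $X$ is trivial over $E$.
\end{itemize}
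Let $M$ be a sufficiently large integer and put $u=w/t^M$. Then there is a
decomposition of $F_1$-algebras $A_1=E\langle u\rangle\times A_1'$, with
$A_1'=0$ if $E'=0$, and there is a $G$-torsor $T$ over $A$ with the following
properties.
\begin{itemize}
\item[($a$)] $T/Q\simeq X\times^N(G/Q)$ as $G/Q$-torsors.
\item[($b$)] Let $k$ be a field and $\Omega=k[z][[\tau]]$. Let
$\lambda:E\langle u\rangle\to\Omega[1/\tau]$ be a ring homomorphism with
$\lambda(u/t)\in z\Omega^*$. Then the pull-back of $T$ to $\Omega[1/\tau]$
has monodromy group $Q$.
\end{itemize}
\end{prop}

\begin{proof}
We begin by choosing $M$. Consider the ring
$$O=\bigcup_MF\langle w/t^M\rangle\subset F[[w]].$$
It satisfies $O/wO=F$. Any finitely many elements of $wO$ lie in $tuR_1$,
with $u=w/t^M$, once $M$ is large. As $R_1$ is $t$-adically complete, the
pair $(O,wO)$ is henselian by Gabber's criterion \cite[Tag 09XI]{St}. The
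same then holds for every finite $O$-algebra.

Lifting idempotents gives $A\otimes_{F[w]}O=C\times C'$ with $C/wC=E$ and
$C'/wC'=E'$. In particular, $C'=0$ if $E'=0$. All closed points of $\Spec C$
lie over $w=0$, so $C$ is \'etale over $O$ by ($i$). Over a henselian pair,
reduction is an equivalence on finite \'etale algebras
\cite[Tag 09ZL]{St}. Hence $C\simeq E\otimes_FO$, and $X$ is trivial over
$C$. All these data are finitely presented. For every large $M$ we therefore
have $A_1=E\langle u\rangle\times A_1'$, together with a trivialization of
$X$ over $E\langle u\rangle$.

The group $N$ acts on $P$ and $Q$ by conjugation. Twisting by $X$ gives
finite \'etale group schemes $\mathcal P\subset\mathcal Q$ over $A$, which
are identified with $P\subset Q$ over $E\langle u\rangle$. Define a
$\mathcal Q$-torsor $Y_1$ and a $\mathcal P$-torsor $Z_1$ over $A_1$ as
follows. Over $A_1'$ they are trivial. Over $E\langle u\rangle$ they are the
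pull-backs of $Y$ and $Z$ under
\begin{equation}\label{sub}
\kappa[y]\to E\langle u\rangle,\qquad y\mapsto u/t.
\end{equation}
Power series in $t/u$ converge in $R_0$. So the composite of (\ref{sub})
with $E\langle u\rangle\to E\otimes_FF_0$ factors through
$\kappa((y^{-1}))=\kappa\otimes\F_p((y^{-1}))$. By (\ref{infty}),
\begin{equation}\label{circle}
Y_1\simeq Z_1\times^{\mathcal P}\mathcal Q\qquad\text{over }A_0.
\end{equation}

Choose a finite $R[u]$-subalgebra $A^\circ\subset A$ with $A^\circ[1/t]=A$.
Then $A_1$ is obtained from the $t$-adic completion of $A^\circ$ by inverting
$t$. So Lemma \ref{runge}($i$) applies to $A\to A_1$, and $Z_1$ comes from a
$\mathcal P$-torsor $\mathcal Z$ over $A$. By (\ref{circle}) and Lemma
\ref{patch}, the torsor $Y_1$ over $A_1$ and the torsor
$\mathcal Z\times^{\mathcal P}\mathcal Q$ over $A_2$ glue to a
$\mathcal Q$-torsor $\mathcal Y$ over $A$.

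The group scheme $\mathcal Q$ acts by automorphisms on the $G$-torsor
$X\times^NG$, and it acts trivially on the quotient by $Q$. Therefore
$$T=\mathcal Y\times^{\mathcal Q}(X\times^NG)$$
is a $G$-torsor satisfying ($a$). Over $E\langle u\rangle$ it is the
pull-back of $Y\times^QG$ under (\ref{sub}).

It remains to check ($b$). The elements of $\Omega[1/\tau]$ that are
algebraic over $\F_p$ lie in $k$. So $\lambda$ and (\ref{sub}) define a
homomorphism $\kappa[y]\to\Omega$. It maps $\kappa$ into $k$, and modulo
$\tau$ it sends $y$ to $cz$ with $c\in k^*$. The algebra
$D=\mathcal O(Y)\otimes_{\kappa[y]}\Omega$ is finite and free over $\Omega$.
Its reduction $D/\tau D\simeq\mathcal O(Y_k)$ is a domain, since $Y$ is
smooth and geometrically connected. As $D$ is $\tau$-adically separated and
has no $\tau$-torsion, it is a domain too. Thus $Y$ stays connected over
$\Omega[1/\tau]$, and ($b$) follows.
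\end{proof}

\section{Covers of affine curves over large fields}

Theorems \ref{large} and \ref{line} are obtained by specialization from a
field of Laurent series. We keep the notation $G,Q,P,N,\kappa$ of section 1.

\begin{prop}\label{laurent}
Let $K$ be any field of characteristic $p$ and $F=K((t))$. Let $U=\Spec A$
be a smooth geometrically connected affine curve over $F$, and $X$ an
$N$-torsor over $U$. Then there is a $G$-torsor $T$ over $U$ with
$T/Q\simeq X\times^N(G/Q)$ whose geometric monodromy group contains $Q$.
\end{prop}

\begin{proof}
We first find the center of the disc. Take $h\in A$ with $dh\neq0$, and let
$X^0\subset X$ be the nonempty open set on which $h:X\to\A^1_F$ is \'etale.
Choose a finite separable extension $E/F$ that contains $\kappa$ and
satisfies $X^0(E)\neq\emptyset$. The field $E$ is complete, so $h(X^0(E))$ is
open in $E$ by the implicit function theorem. There are only finitely many
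proper subfields of $E$ containing $F$, and each is closed and nowhere
dense. Hence some $\xi\in X^0(E)$ satisfies $F(h(\xi))=E$. Its image in $U$
is a closed point $e$ with residue field $E$, and $X$ is trivial over $e$.

Next we find $w$. Choose $g\in A$ with a pole at every point at infinity of
the regular completion of $U$. Substituting $g$ into the minimal polynomial
of $g(e)$, we may assume that $g(e)=0$. Let $w_0\in A$ be a uniformizer at
$e$. For large $j$, the function $w=w_0+g^j$ is a uniformizer at $e$ and has
a pole at every point at infinity. Therefore $w:U\to\A^1_F$ is finite, it
is \'etale at $e$, and $A/wA=E\times E'$. Let $T$ be the torsor given by
Proposition \ref{glue} with $R=K[[t]]$.

Choose a finite extension $L/E$ over which all connected components of
$T_{\overline F}$ are defined. The monodromy group of $T_L$ is then the
geometric monodromy group of $T$. By Cohen's structure theorem, the
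valuation ring of $L$ has the form $k[[\tau]]$. Put $\Omega=k[z][[\tau]]$.
The inclusion $E\subset L$ and the substitution $u\mapsto tz$ define a
homomorphism $E\langle u\rangle\to\Omega[1/\tau]$ as in Proposition
\ref{glue}($b$). The resulting morphism $\Spec\Omega[1/\tau]\to U$ factors
through $U_L$. So the monodromy group of $T_L$ contains $Q$.
\end{proof}

We shall use the following observation twice. The geometric monodromy group
of a $G$-torsor $T$ contains $Q$ exactly when $T$ and $T/Q$ have the same
number of geometric connected components. In a family of finite type over
an integral Noetherian base, these numbers are constant on a dense open
set \cite[IV, 9.7.8]{EGA}. So if the geometric monodromy group of the
generic fibre contains $Q$, the same holds for all fibres over a dense open
set.

\begin{proof}[Proof of Theorem \ref{large}]
Let $P$ be an admissible subgroup normalized by the image of $\psi$. Then
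$\psi$ defines an $N$-torsor $X$ over $U$. Apply Proposition \ref{laurent} to
$U_F$ and $X_F$, where $F=K((t))$. The torsor $T$ and the isomorphism
$T/Q\simeq X_F\times^N(G/Q)$ are defined over $U_\Lambda$ for some finitely
generated $K$-subalgebra $\Lambda\subset F$. After inverting one element of
$\Lambda$, the geometric monodromy group of every fibre contains $Q$.

Since $K$ is large, there is a $K$-homomorphism $\Lambda\to K$. The
corresponding fibre is a $G$-torsor over $U$, and a suitable conjugate of
its monodromy homomorphism is the required $\varphi$. For the last
assertion, take $G=Q$ and $\psi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
Suppose that $Q$ is quasi-$p$ and that $H$ is as in the statement. Apply
Theorem \ref{large} to the composite $\psi:\pi_1(\A^1_K)\to\Gal_K\to H$ of
two surjections. As $\psi$ is trivial on the geometric fundamental group,
$\varphi$ maps that group onto $Q$. As $G=QH$, the homomorphism $\varphi$ is
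surjective.

Conversely, let $\varphi:\pi_1(\A^1_K)\to G$ be a surjection with geometric
image $Q$. Then $Q$ is quasi-$p$. Let $D\subset\Gal_{K(x)}$ be a
decomposition group at $\infty$, with inertia group $I$ and wild inertia
group $I^w$, so that $D/I=\Gal_K$. Consider the subgroup of $D$ that fixes a
compatible system of roots $x^{1/m}$, $p\nmid m$. It is an extension of
$\Gal_K$ by the pro-$p$ group $I^w$. This extension splits, because $\Gal_K$
has $p$-cohomological dimension at most $1$ \cite[I.3.4, II.2.2]{Se}. Let
$\sigma:\Gal_K\to D$ be a section, and put
$$H=\varphi(\sigma(\Gal_K)),\qquad P=\varphi(I^w).$$
Then $G=QH$, condition ($i$) holds, and $H$ normalizes $P$.

We check that $P$ is admissible. The connected $Q$-torsor over
$\A^1_{\overline K}$ defined by $\varphi$ has inertia group $\varphi(I)$ at
$\infty$. After a tame pull-back $x=y^m$ we get a connected $Q$-torsor $Y'$
with inertia group $P$. So there are an \'etale neighbourhood
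$V\to\PP^1_{\overline K}$ of $\infty$ and a section of $Y'/P$ over
$V\times_{\PP^1}\A^1$. These data are defined over a finitely generated
$\overline\F_p$-subalgebra of $\overline K$. Specializing at a general closed
point gives a connected $Q$-torsor over $\A^1_{\overline\F_p}$ with an
inertia group contained in $P$.

Finally, let $\Gal_K$ be projective, as it is for PAC fields
\cite[Theorem 11.6.2]{FJ}. If $(G,Q)$ occurs over $\A^1_K$, then
$Q\subset p(G)$, so $G/p(G)$ is a quotient of $\Gal_K$. Conversely, let $S$
be a Sylow $p$-subgroup of $G$. By the Frattini argument, its normalizer
maps onto $G/p(G)$. Any surjection $\Gal_K\to G/p(G)$ lifts to this
normalizer, and the image $H$ of the lift satisfies the conditions of the
theorem for $Q=p(G)$.
\end{proof}

\section{Covers of the affine line over finite fields}

We turn to Theorem \ref{finite}. The necessity of the conditions was noted
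in the introduction, and the first assertion follows from the second with
$Q=p(G)$. If $p\nmid|G|$, then $Q=1$ and $G$ is cyclic, so an extension of
the field of constants realizes $(G,Q)$. Only finitely many pairs $(p,Q)$
remain. It is therefore enough to fix $p$ and a normal quasi-$p$ subgroup
$Q$ with $G/Q$ cyclic, and to realize $(G,Q)$ for all large powers $q$ of $p$.

Let $P$ be a Sylow $p$-subgroup of $Q$ and $N$ its normalizer in $G$. By the
Frattini argument, $G=QN$. So there is a cyclic subgroup
$C=\langle g\rangle\subset N$ with $G=QC$. Let $C$ permute independent
variables $z_c$, $c\in C$, by translation, and put
$$K'=\F_p(z_c:c\in C),\quad K=(K')^C,\quad F'=K'((t)),\quad F=K((t)).$$
The extension $F'/F$ is Galois with group $C$. Apply Proposition
\ref{laurent} to $U=\A^1_F$ and $X=\A^1_{F'}\times^CN$.

Spreading out the result, we obtain a finitely generated $\F_p$-subalgebra
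$\Lambda\subset F$ and the following objects over $B=\Spec\Lambda$:
\begin{itemize}
\item[($i$)] a $C$-torsor $B'=\Spec\Lambda'\to B$ with
$\Lambda'\otimes_\Lambda F=F'$;
\item[($ii$)] a $G$-torsor $T$ over $\A^1_B$ with
$T/Q\simeq\A^1_{B'}\times^C(G/Q)$.
\end{itemize}
By the observation in section 2, we may shrink $B$ so that the geometric
monodromy group of every fibre $T_b$ contains $Q$.

Since $\Lambda'$ is flat over $\Lambda$, it embeds in $F'$. The ring
$F'\otimes_{\F_p}\F_q=\F_q(z_c:c\in C)((t))$ is a field for every $q$. Hence
$B'$ is a geometrically integral variety over $\F_p$. Let $d$ be its
dimension.

We now apply the usual Chebotarev argument. The endomorphism
$g^{-1}\mathrm{Fr}_q$ of $B'_{\overline\F_p}$ is the Frobenius of a twisted
form of $B'_{\F_q}$, so the trace formula counts its fixed points. The
automorphism $g$ has finite order and commutes with $\mathrm{Fr}_q$. By
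\cite[3.3.4]{De}, the eigenvalues of $g^{-1}\mathrm{Fr}_q$ on
$H^i_c(B'_{\overline\F_p},\mathbb Q_\ell)$, $\ell\neq p$, have absolute value
at most $q^{i/2}$. The trace on $H^{2d}_c$ is $q^d$. Thus
$$\#\{b'\in B'(\overline\F_p):\ \mathrm{Fr}_q(b')=g(b')\}
=q^d+O(q^{d-1/2}),$$
with an implied constant independent of $q$.

For all large $q$ there is therefore such a point $b'$. Its image $b$ lies
in $B(\F_q)$, and the fibre $B'_b$ is a connected $C$-torsor over $\F_q$.
By ($ii$), the $G/Q$-torsor $T_b/Q$ over $\A^1_{\F_q}$ is connected and
geometrically trivial. So the geometric monodromy group of $T_b$ is exactly
$Q$, and its monodromy group is $QC=G$. This proves Theorem
\ref{finite}. \qed

\section{Covers of the complement of a normal crossing divisor}

To prove Theorem \ref{local}, we apply Proposition \ref{glue} with
$$R=k[[x_1,\dots,x_n]],\qquad t=x_1\cdots x_r,$$
so that $\Spec F=U_{n,r}$. We then restrict the resulting cover of $\A^1_F$
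to a section. Put $Q=p(G)$, and let $P$ be a Sylow $p$-subgroup normalized
by $H$. Replacing $H$ by its prime-to-$p$ part, we may choose a surjection
$\mu_m^r\to H$ with $m\geq2$ prime to $p$.

Put $s_i=x_i^{1/m}$ for $i\leq r$ and $s_i=x_i$ for $i>r$. Let
$R'=k[[s_1,\dots,s_n]]$ and $E=R'[1/t]$. Then $\Spec E$ is a connected
$\mu_m^r$-torsor over $F$. Consider the element
$$\theta=\sum_{i=1}^rx_1\cdots x_{i-1}s_i\in s_1(R')^*.$$
If $\zeta\in\mu_m^r$ is nontrivial and $i$ is the first index with
$\zeta_i\neq1$, then
\begin{equation}\label{diff}
\theta-\zeta\theta\in x_1\cdots x_{i-1}s_i\,(R')^*.
\end{equation}
These differences are invertible in $E$. Hence the polynomial
$f(x)=\prod_\zeta(x-\zeta\theta)\in R[x]$ has invertible discriminant in
$F$, and $F[x]/(f)\simeq E$.

The hypotheses of Proposition \ref{glue} thus hold for $A=F[x]$, $w=f(x)$,
$E'=0$, and the $N$-torsor $X$ induced from $\A^1_E$ by
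$\mu_m^r\to H\subset N$. For each large $M$ we get a $G$-torsor $T$ over
$\A^1_F$. Let $T'$ be its restriction to the section $x=x_2$. By property
($a$), the monodromy group of $T'$ maps onto $G/Q$. We show that it contains
$Q$ if $M$ is large enough.

Put $v=x_2-\theta$. Since $\theta$ is $s_1$ times a unit, we have
$R'=k[[v,s_2,\dots,s_n]]$. For an integer $\nu>m$, define a continuous
$k$-homomorphism $\rho:R'\to\Omega=k[z][[\tau]]$ by
$$\rho(v)=\tau^\nu z,\qquad \rho(s_2)=\dots=\rho(s_n)=\tau.$$
Then $\rho(x_2)=\tau^a$ with $a\in\{1,m\}$, and
$\rho(\theta)=\tau^a-\tau^\nu z$. It follows that
$\rho(s_1)\in\tau^a\Omega^*$. So every monomial in the $s_i$ is sent to a
unit times a power of $\tau$ whose exponent does not depend on $\nu$. Now use
(\ref{diff}) and the factorization
$$f(x_2)=v\prod_{\zeta\neq1}(v+\theta-\zeta\theta).$$
They give integers $b\geq1$ and $c$, independent of $\nu$, such that for all
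large $\nu$
$$\rho(t)\in\tau^b\Omega^*,\qquad \rho(f(x_2))\in\tau^{\nu+c}z\,\Omega^*.$$

Take $M$ large and $\nu=b(M+1)-c$. Let $\lambda:F[x]\to\Omega[1/\tau]$ be the
substitution $x=x_2$ followed by $\rho$. For $u=f(x)/t^M$ we have
$\lambda(u/t)\in z\Omega^*$. In particular, $\lambda$ maps $R[u]$ into
$\Omega$, which is $\rho(t)$-adically complete. So $\lambda$ extends to
$A_1=E\langle u\rangle$. By property ($b$), the pull-back of $T$ under
$\lambda$ has monodromy group $Q$. This torsor is also the pull-back of $T'$
under $\rho$. Hence the monodromy group of $T'$ contains $Q$, and so it
equals $G$.

For the converse we use a valuation argument of the kind introduced in
\cite{HP}. Let $G\in\pi_A(U_{n,r})$ with $p^2\nmid|G|$. By Abhyankar's lemma
\cite[XIII, 5.3]{SGA}, a connected cover of $U_{n,r}$ that is tame along all
the divisors $x_i=0$ is dominated by a Kummer cover $\Spec E$ as above. So
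$G/p(G)$ is abelian and generated by $r$ elements, and we are done if
$p\nmid|G|$.

Otherwise the inertia group along one of the divisors, say $x_1=0$, has
order divisible by $p$. Its wild inertia subgroup is then a Sylow
$p$-subgroup $S$ of $G$, and the decomposition group normalizes $S$. The
completion of the fraction field of $R$ along $x_1=0$ embeds in
$L=k((x_n))\cdots((x_1))$. Hence the image $D$ of $\Gal_L$ in $G$ may be
taken to normalize $S$.

The field $L$ is henselian with residue field $k$ and value group $\Z^n$.
So $D$ is a semidirect product of a normal $p$-subgroup and an abelian group
$D_0$ of order prime to $p$. The Kummer covers stay connected over $L$, so
$D_0$ maps onto $G/p(G)$. Lifting $r$ generators of $G/p(G)$ to $D_0$ gives
the required subgroup $H$. \qed

\section{Two examples}

The obstruction in the first example is of the type found in \cite{HP}.
Theorem \ref{line} shows that it is the only one.

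\begin{ex}
Let $p=3$ and $K=\F_q((t))$, where $q$ is a power of $3$. There is a group
$G=SL_2(\F_3)\rtimes(\Z/2\Z)^2$ such that $G/p(G)$ is a Galois group over $K$
for all $q$, while $G\in\pi_A(\A^1_K)$ if and only if $q\equiv3\bmod4$.
\end{ex}

Let $Q=SL_2(\F_3)$, let $\Pi\subset Q$ be its quaternion subgroup of order
$8$, and put
$$G=(Q\times\Pi)/\langle(-1,-1)\rangle.$$
Then $p(G)=Q$, and the image of the diagonal copy of $\Pi$ is a complement
to $Q$ isomorphic to $(\Z/2\Z)^2$. The latter is the Galois group of
$\F_{q^2}((t^{1/2}))$ over $K$.

The normal quasi-$3$ subgroups of $G$ are $1$ and $Q$. The group $G$ has no
nontrivial normal $3$-subgroup and is not metacyclic, so it is not a Galois
group over $K$. Thus $G\in\pi_A(\A^1_K)$ exactly when the pair $(G,Q)$ occurs.

The admissible subgroups of $Q$ are its subgroups $S$ of order $3$. The
normalizer of $S$ in $G$ is $S\times\Pi$, with $\Pi$ embedded as the second
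factor. A subgroup $H$ of this normalizer satisfies $QH=G$ exactly when it
contains $\Pi$. By Theorem \ref{line}, the pair $(G,Q)$ occurs if and only if
$\Pi$ is a Galois group over $K$. The tame Galois group of $K$ has two
generators $\sigma,\tau$ and the relation $\sigma\tau\sigma^{-1}=\tau^q$. It
maps onto $\Pi$ if and only if $q\equiv3\bmod4$.

\begin{ex}
Let $p=5$ and $G=\mathrm{Aut}(A_6)=P\Gamma L_2(\F_9)$. Then
$G\in\pi_A(U_{n,r})$ if and only if $r\geq2$.
\end{ex}

Here $p(G)=PSL_2(\F_9)$ and $G/p(G)\simeq(\Z/2\Z)^2$, so $r\geq2$ is
necessary. Identifying $\F_9^2$ with $\F_{81}$, we find in $G$ the subgroup
$$(\F_{81}^*/\F_9^*)\rtimes\Gal(\F_{81}/\F_3)\simeq\Z/10\Z\rtimes\Z/4\Z,$$
which normalizes a Sylow $5$-subgroup. The involution in $\Z/10\Z$ lies in
$PGL_2(\F_9)$ but not in $PSL_2(\F_9)$. It commutes with the generator of
$\Z/4\Z$, which does not lie in $PGL_2(\F_9)$. These two elements generate an
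abelian group $H$ with $G=p(G)H$, and Theorem \ref{local} applies.

\end{document}
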